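\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{qst}[thm]{Question}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\hol}{\mathrm{hol}}

\title[Preimages of Anosov endomorphisms]{Equidistribution of preimages for Anosov endomorphisms on the 2-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

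\begin{abstract}
Let $f$ be a non-invertible, non-expanding Anosov endomorphism on $\TT^2$. We prove that if $f$ is real-analytic, then the $n$-th preimages of every point equidistribute, exponentially fast and uniformly in the point. In particular, $f$ is topologically exact.

For $C^\infty$ maps we identify the only obstruction. If $f$ has no invariant unstable bundle, then equidistribution holds if and only if there is no point at which all unstable manifolds have contact of infinite order.

This obstruction does occur. We construct area-preserving $C^\infty$ Anosov endomorphisms, arbitrarily $C^1$-close to a linear one, with a totally invariant Cantor set.
\end{abstract}

\maketitle

\section{Introduction}

The distribution of iterated preimages is a classical theme of non-invertible dynamics. For an expanding map, the $n$-th preimages of any point equidistribute towards the measure of maximal entropy. By the work of Brolin \cite{Bro}, Lyubich \cite{Lyu} and Freire, Lopes and Ma\~n\'e \cite{FLM}, this remains true for rational maps of degree at least two, with at most two exceptional points. The density of all backward orbits also serves as a hypothesis in the study of robust transitivity \cite{LP}.

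Much less is known when there is a contracting direction. The basic examples are the Anosov endomorphisms of Ma\~n\'e and Pugh \cite{MP} and Przytycki \cite{Prz}. For them, Mihailescu \cite{Mih} proved that the Ces\`aro averages of the distributions of preimages converge to an \emph{inverse SRB measure}. The convergence is in $L^1$ with respect to the starting point. Janeiro and Saghin \cite{JS} have recently studied inverse SRB measures beyond uniform hyperbolicity, again for Lebesgue almost every starting point.

As for results at every point, An, Gan, Gu and Shi \cite{AGGS} showed that preimages under an irreducible non-invertible linear map become dense exponentially fast. Density passes to maps conjugate to a linear one, but a typical Anosov endomorphism is not of this kind. Azimi and Tajbakhsh \cite{AT} considered whether transitivity forces all backward orbits to be dense, under an additional condition on the eigendirections of the derivative. To our knowledge, the following question has remained open even on $\TT^2$, where every Anosov endomorphism is transitive.

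\begin{qst}\label{qst}
Let $f$ be a non-invertible Anosov endomorphism on $\TT^2$. Are the iterated preimages of \emph{every} point dense? Do they equidistribute, and at what speed?
\end{qst}

\begin{rmk}
The classical proofs use that most inverse branches contract. Here every inverse branch expands the stable leaves, so the preimages of two nearby points separate exponentially fast. For this reason, information at almost every point does not pass to a given point by continuity.
\end{rmk}

We answer Question \ref{qst} for real-analytic maps and for $C^\infty$ maps. The two answers are different.

In the whole paper, an \emph{Anosov endomorphism} is a $C^\infty$ covering map $f:\TT^2\to\TT^2$ with $D\geqslant2$ sheets and a continuous invariant line field $E^s$, such that $Df$ uniformly contracts $E^s$ and uniformly expands $T\TT^2/E^s$. Put
\[
P\ph(x)=\frac1D\sum_{f(y)=x}\ph(y),\qquad \|\ph\|_{\Lip}=\sup|\ph|+\Lip(\ph).
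\]
A probability measure $\mu$ is \emph{balanced} if $\mu(P\ph)=\mu(\ph)$ for all continuous $\ph$. We say that $f$ has \emph{exponential equidistribution of preimages} if there are a probability measure $\mu$, $C>0$ and $\theta\in(0,1)$ such that
\begin{equation}\label{eq-main}
\Big|\frac1{D^n}\sum_{f^n(y)=x}\ph(y)-\int\ph\,d\mu\Big|\leqslant C\theta^n\|\ph\|_{\Lip}
\end{equation}
for all $x\in\TT^2$, all $n\geqslant0$ and all Lipschitz $\ph$. By mollification, H\"older functions then satisfy such an estimate too.

\subsection{Equidistribution in the analytic case}

Our main result needs no genericity, no volume preservation and no closeness to a linear map.

\begin{maintheorem}\label{thm-A}
Every real-analytic Anosov endomorphism on $\TT^2$ has exponential equidistribution of preimages. The limit measure has full support.
\end{maintheorem}

By the result of \cite{Mih} recalled above, the limit is the inverse SRB measure.

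\subsection{The obstruction in the smooth case}

A \emph{past} of $x$ is a sequence $\omega=(x_0,x_1,\dots)$ with $x_0=x$ and $f(x_{j+1})=x_j$. Each past determines an unstable direction $E^u_\omega(x)$ and a smooth local unstable curve $W^u_\omega(x)$. The map $f$ is \emph{special} if $E^u_\omega(x)$ is independent of $\omega$ for every $x$. We call a point $x$ \emph{flat} if all the curves $W^u_\omega(x)$ have contact of infinite order at $x$.

Special maps are conjugate to linear ones and always satisfy \eqref{eq-main}, see Proposition \ref{prop-special}. The other maps are described by the next theorem.

\begin{maintheorem}\label{thm-B}
For a non-special Anosov endomorphism $f$ on $\TT^2$, the following are equivalent:
\begin{enumerate}
\item $f$ has exponential equidistribution of preimages;
\item $f$ has only one balanced measure;
\item $\bigcup_{n\geqslant0}f^{-n}(x)$ is dense for every $x\in\TT^2$;
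\item every point has at least two unstable directions;
\item $f$ has no flat point.
\end{enumerate}
\end{maintheorem}

These conditions can fail, so analyticity cannot be dropped from Theorem \ref{thm-A}.

\begin{maintheorem}\label{thm-C}
Let $A$ be a linear Anosov endomorphism on $\TT^2$ with stable eigenvalue $\lambda_s$. For every large $N$ there is a sequence of area-preserving $C^\infty$ Anosov endomorphisms $f_m$ such that:
\begin{enumerate}
\item each $f_m$ has a Cantor set $K_m$ with $f_m^{-1}(K_m)=K_m$;
\item $f_m\to A^N$ in the $C^k$-topology for every integer $k\geqslant1$ with $|\lambda_s|^2|\det A|^{k-1}<1$.
\end{enumerate}
\end{maintheorem}

\begin{rmk}
The value $k=1$ is always allowed. Any prescribed $k$ is allowed if $A$ has determinant $2$ and sufficiently large trace.
\end{rmk}

We record some consequences. The second should be compared with the theorem of Micena and Tahzibi \cite{MT}, which gives infinitely many unstable directions on a residual set.

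\begin{maincor}\label{cor-D}
\begin{enumerate}
\item A real-analytic Anosov endomorphism on $\TT^2$ is topologically exact: every non-empty open set is mapped onto $\TT^2$ by some iterate.
\item If it is not special, then every point has uncountably many unstable directions.
\item Exponential equidistribution of preimages holds on a $C^1$-open and $C^\infty$-dense set of Anosov endomorphisms on $\TT^2$.
\end{enumerate}
\end{maincor}

\subsection{Comparison to random walks and strong foliations}

Choosing a preimage at random defines a Markov chain whose stationary measures are the balanced measures. For random surface diffeomorphisms, Brown and Rodriguez Hertz \cite{BRH} showed that a hyperbolic stationary measure with random stable direction is atomic or SRB. See B\'enard and Zhang \cite{BZ} for recent equidistribution results for random diffeomorphisms. Condition (4) of Theorem \ref{thm-B} is the analogue of the randomness of the stable direction. In Theorem \ref{thm-A} it is not assumed: for non-special maps it is a conclusion.

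One may also view the fibers of $f^n$ as pieces of strong stable leaves, as in \cite{AGGS}. Then Question \ref{qst} corresponds to the minimality and equidistribution problems for strong foliations of Anosov diffeomorphisms, see \cite{ACW}.

Our proof does not use measure rigidity. We show that $P^n\ph$ has little oscillation at small scales along stable leaves, uniformly in $n$. This plays the role of the equicontinuity in \cite{Lyu}. The oscillation at one scale is a Hilbert-space valued martingale on the tree of preimages. At two suitably placed vertices it cannot have small variance at both, since different unstable curves produce different shifts. A counting argument then shows that the loss occurs with positive frequency along all but exponentially few branches.

Obtaining cancellation from non-integrability is the idea of Dolgopyat \cite{Dol}. An induction on trees for fractal measures was developed by Dyatlov and Jin \cite{DJ}, and non-integrability of finite order is central in the work of Tsujii and Zhang \cite{TZ}. We use these ideas but none of the estimates of those papers.

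\medskip\noindent\textbf{Organization of this paper.}
Section \ref{sec-pre} recalls the background and treats special maps and flat points of analytic maps. Section \ref{sec-arcs} proves equidistribution after averaging over a stable arc. Section \ref{sec-osc} contains the main estimate, which removes this averaging. Theorems \ref{thm-A} and \ref{thm-B} and Corollary \ref{cor-D} are deduced in Section \ref{sec-proofs}, and Theorem \ref{thm-C} is proved in Section \ref{sec-example}.

\section{Preliminaries}\label{sec-pre}

Unless stated otherwise, $C$ and the constants in $O(\cdot)$ depend only on $f$ and on one auxiliary function $\vartheta$, fixed in Section \ref{sec-arcs}.

\subsection{The linearization and special endomorphisms}

Let $F:\RR^2\to\RR^2$ be a lift of $f$ and let $A$ be the action of $f$ on $\ZZ^2$. Then $F$ is an Anosov diffeomorphism \cite{MP}. We use the following known facts, all collected in \cite[Section 2.1]{AGGS}.

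\begin{prop}[\cite{AH,MoT,AGGS}]\label{prop-known}
\begin{enumerate}
\item The matrix $A$ has irrational eigenvalues with $|\lambda_s|<1<|\lambda_u|$. There is a homeomorphism $H$ of $\RR^2$ at bounded distance from the identity, with $H^{\pm1}$ uniformly continuous, such that $H\circ F=A\circ H$.
\item For $m\in\ZZ^2$, the vector $H(x+m)-H(x)-m$ lies in the stable line of $A$. It vanishes if $f$ is special.
\item Every stable or unstable leaf of $F$ has dense projection to $\TT^2$.
\item The sets $A^{-n}(x)$ are $CD^{-n/2}$-dense in $\TT^2$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop-special}
A special Anosov endomorphism has exponential equidistribution of preimages, with a limit measure of full support.
\end{prop}

\begin{proof}
The map $H$ descends to a conjugacy $\bar H$ on $\TT^2$. Its inverse is H\"older continuous. Indeed, if $|a-b|\leqslant\e\max\{\|A\|,\|A^{-1}\|\}^{-k}$ with $\e$ small, then the $F$-orbits of $H^{-1}(a)$ and $H^{-1}(b)$ stay close at all times $|j|\leqslant k$. So these two points are exponentially close in $k$.

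Now $P^n\ph(x)$ is the mean of the H\"older function $\ph\circ\bar H^{-1}$ over a coset of the finite group $\ker A^n$. The Voronoi cells of this coset have equal area and diameter $O(D^{-n/2})$. This gives \eqref{eq-main} with $\mu=(\bar H^{-1})_*\mathrm{Leb}$.
\end{proof}

\subsection{Affine parameters and holonomies}\label{subsec-affine}

By Proposition \ref{prop-known}(2), the stable foliation is orientable. Let $e^s$ be a unit vector field spanning $E^s$ and let $e^\perp$ be its rotation by a right angle. Write
\[
Df\,e^s(x)=\lambda(x)e^s(fx),\qquad Df\,e^\perp(x)\in\kappa(x)e^\perp(fx)+E^s(fx).
\]
The field $e^s$ and the function $\lambda$ are $\alpha$-H\"older for some $\alpha\in(0,1)$.

Passing to an iterate does not change the flat points. Also, \eqref{eq-main} for an iterate implies \eqref{eq-main} for $f$, because $P$ does not increase the uniform norm. So from now until the end of Section \ref{sec-osc} we assume that
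\begin{equation}\label{eq-norm}
\Lambda^{-1}\leqslant\lambda\leqslant\tfrac12,\qquad\kappa\geqslant2,\qquad\|Df\|\leqslant\Lambda
\end{equation}
for a constant $\Lambda$, and that $f$ expands all unstable curves by a factor at least $2$.

Let $\Omega_x$ be the set of pasts of $x$. We give it the probability for which $x_{j+1}$ is uniformly distributed in $f^{-1}(x_j)$, and denote expectation by $\EE_x$. A \emph{cylinder of length $j$} is obtained by fixing $x_1,\dots,x_j$. A past $\omega$ determines inverse branches $f_\omega^{-j}$ on a small ball around $x$ and along the stable leaf $W^s(x)$. For $x'$ near $x$ these branches identify $\Omega_x$ with $\Omega_{x'}$, preserving cylinders and probabilities. We make this identification without further mention.

Stable leaves carry the usual non-stationary linearization \cite{KL}. Let $\sigma_x:\RR\to W^s(x)$ be the inverse of the map
\[
y\longmapsto\int_x^y\ \prod_{j\geqslant0}\frac{\lambda(f^jz)}{\lambda(f^jx)}\,dz,
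\]
where $dz$ is signed arclength. This formula shows that $\sigma_y^{-1}\circ\sigma_x$ is affine for $y\in W^s(x)$, and that
\begin{equation}\label{eq-sigma}
f\circ\sigma_x(t)=\sigma_{fx}(\lambda(x)t),\qquad|\sigma_x'(t)|=1+O(|t|^\alpha)\quad\text{for }|t|\leqslant1.
\end{equation}

For nearby $x,x'$ and a past $\omega$, sliding along the curves $W^u_\omega$ defines a holonomy $\hol_\omega$ from $W^s_{loc}(x)$ to $W^s_{loc}(x')$. By the standard absolute continuity theorem, it is $C^1$, and its derivative at $z$ with respect to arclength is
\begin{equation}\label{eq-jac}
\prod_{j\geqslant1}\frac{\lambda(f_\omega^{-j}\hol_\omega z)}{\lambda(f_\omega^{-j}z)}=1+O\big(d(z,\hol_\omega z)^\alpha\big).
\end{equation}
Give $\Omega_x$ the metric in which cylinders of length $j$ have diameter $2^{-j}$. Then $\hol_\omega(z)$ is Lipschitz in $(z,\omega)$. The logarithm of the $j$-th factor in \eqref{eq-jac} is $O(2^{-\alpha j})$, and its H\"older constant grows at most exponentially in $j$. Hence the derivative is uniformly H\"older in $(z,\omega)$. We refer to \cite{Prz,QXZ} for invariant manifolds of endomorphisms.

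\subsection{Contact of unstable curves}

In the chart $(u,v)\mapsto x+ue^\perp(x)+ve^s(x)$, the curve $W^u_\omega(x)$ is a graph $v=\gamma_{x,\omega}(u)$ over a fixed interval around $0$. For every $r$, the function $\gamma_{x,\omega}$ depends continuously on $(x,\omega)$ in the $C^r$-topology. Let $S_0=\TT^2$ and
\[
S_j=\big\{x\ \big|\ \gamma^{(i)}_{x,\omega}(0)\text{ is independent of }\omega\text{ for }1\leqslant i\leqslant j\big\}.
\]
These sets are compact and nested, and their intersection is the set of flat points. Since $f$ maps unstable curves to unstable curves and preserves orders of contact,
\begin{equation}\label{eq-back}
f^{-1}(S_j)\subset S_j.
\end{equation}

The next lemma is the only place where analyticity is used.

\begin{lem}\label{lem-analytic}
A real-analytic Anosov endomorphism with a flat point is special.
\end{lem}

\begin{proof}
The unstable leaves of $F$ are real-analytic, since the graph transform can be carried out on holomorphic graphs over a small complex disc. They are properly embedded lines by Proposition \ref{prop-known}(1).

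Let $\tilde x$ be a lift of a flat point. The curves $W^u_F(\tilde x+m)-m$, for $m\in\ZZ^2$, have contact of infinite order at $\tilde x$, so they all coincide. Hence the closed $\ZZ^2$-invariant set
\[
\{z\in\RR^2\mid E^u_F(z+m)=E^u_F(z)\text{ for all }m\in\ZZ^2\}
\]
contains $W^u_F(\tilde x)$. By Proposition \ref{prop-known}(3), it is all of $\RR^2$. The projections of the backward $F$-orbits of the points $z+m$ meet every cylinder of pasts of the projection of $z$. By continuity in the past, $f$ is special.
\end{proof}

\section{Equidistribution of stable arcs}\label{sec-arcs}

For a compact arc $I$ in a stable leaf, let $|I|$ be its length. Let $m_I$ be the probability measure on $I$ which is uniform in the affine parameter. The next result holds for every Anosov endomorphism. Its proof is a variant of the coupling method, cf.\ \cite{You}.

\begin{prop}\label{prop-arcs}
There are a balanced measure $\mu_f$ of full support and $\theta\in(0,1)$ such that
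\[
|m_I(P^n\ph)-\mu_f(\ph)|\leqslant C\theta^n\big(1+|I|^{-1}\big)\|\ph\|_{\Lip}
\]
for all stable arcs $I$ and all $n\geqslant0$.
\end{prop}

\begin{proof}
Let $\ph$ be real with $\|\ph\|_{\Lip}\leqslant1$. For $n\geqslant0$, let $\mathcal V_n$ be the smallest closed interval containing all the numbers $m_I(P^n\ph)$ with $|I|\geqslant1$. Put $\mathcal V_n=[-1,1]$ for $n<0$, and let $V_n$ be the length of $\mathcal V_n$.

By \eqref{eq-sigma}, $m_I(P\psi)$ is the mean of $m_{I'}(\psi)$ over the $D$ lifts $I'$ of $I$, and $|I'|\geqslant2|I|$. So the intervals $\mathcal V_n$ are nested, and
\begin{equation}\label{eq-short}
|I|\geqslant2^{-i}\quad\Longrightarrow\quad m_I(P^n\ph)\in\mathcal V_{n-i}.
\end{equation}
Fix a small $\rho>0$ and write $I_x=\sigma_x([0,\rho])$. Fix $j_0$ with $2^{-j_0}\leqslant\rho/2$.

\begin{claim}\label{claim-close}
There is $\alpha'\in(0,1)$ with the following property. For every $\e>0$ there is $\delta>0$ such that $d(x,x')<\delta$ implies
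\[
|m_{I_x}(P^n\ph)-m_{I_{x'}}(P^n\ph)|\leqslant C2^{-n}+C\sum_{j\geqslant1}\min\{\e,2^{-\alpha'j}\}V_{n-j-j_0}.
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-close}]
Let $p(\cdot,\omega)$ be the density of the image of the uniform probability on $[0,\rho]$ under $\sigma_{x'}^{-1}\circ\hol_\omega\circ\sigma_x$. On $[-\rho,3\rho]\times\Omega_x$ define
\[
r(t,\omega)=p(t,\omega)-\rho^{-1}\mathbf 1_{[0,\rho]}(t),\qquad\Psi(t,\omega)=\ph\big(f_\omega^{-n}\sigma_{x'}(t)\big).
\]
Since $f_\omega^{-n}$ contracts $W^u_\omega$, the difference to be estimated is $\int r\Psi+O(2^{-n})$. We have $\int r=0$. By \eqref{eq-jac}, $\|r\|_{L^1}\leqslant\e$ when $\delta$ is small.

Partition $[-\rho,3\rho]\times\Omega_x$ into products of dyadic subintervals of generation $j$ and cylinders of length $j$. Let $r_j$ be the conditional expectation of $r$ with respect to this partition. Then $r_0=0$. The density $p$ is a H\"older function times the indicator of an interval with H\"older endpoints. Therefore $\|r-r_j\|_{L^1}\leqslant C2^{-\alpha'j}$ for some $\alpha'$, and
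\[
\|r_j-r_{j-1}\|_{L^1}\leqslant C\min\{\e,2^{-\alpha'j}\}.
\]
For $j\leqslant n$, the mean of $\Psi$ on an atom of generation $j$ is $m_{I'}(P^{n-j}\ph)$ for an arc with $|I'|\geqslant2^{-j_0}$. So this mean lies in $\mathcal V_{n-j-j_0}$, which is trivially true for $j>n$ as well. Since $r_j-r_{j-1}$ is constant on these atoms and has integral zero,
\[
\Big|\int(r_j-r_{j-1})\Psi\Big|\leqslant\|r_j-r_{j-1}\|_{L^1}V_{n-j-j_0}.
\]
Summing over $j$ proves the claim.
\end{proof}

Choose $\e$ so small that $C\sum_j\min\{\e,2^{-\alpha'j}\}2^{\alpha'j/2}\leqslant\frac14$, and take the corresponding $\delta$. Fix a ball $U$ of diameter less than $\delta$.

All stable leaves are dense. By compactness, there is $n_0\geqslant3$ such that the middle third of every stable arc $I$ with $2^{n_0}\leqslant|I|\leqslant2^{n_0+1}$ contains a point $x\in U$. Thus
\[
m_I=p_0\,m_{I_x}+(1-p_0)\nu,
\]
where $p_0\in(0,1)$ is independent of $I$, and $\nu$ is a convex combination of measures $m_{I'}$ with $|I'|\geqslant2^{-j_0}$. For a longer arc, $m_I$ is a convex combination of such measures. From \eqref{eq-short} and the claim we get, for $n\geqslant0$,
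\[
V_{n+n_0}\leqslant(1-p_0)V_{n-j_0}+p_0\Big(C2^{-n}+C\sum_{j\geqslant1}\min\{\e,2^{-\alpha'j}\}V_{n-j-j_0}\Big).
\]
Take $\theta\in[2^{-\alpha'/2},1)$ with $\theta^{n_0+j_0}\geqslant1-p_0/2$, and $K\geqslant\max\{4C,2\theta^{-n_0}\}$. If $V_k\leqslant K\theta^k$ for all $k<n+n_0$, then the right-hand side is at most
\[
K\theta^{n-j_0}(1-p_0/2)\leqslant K\theta^{n+n_0}.
\]
By induction, $V_n\leqslant K\theta^n$ for all $n$.

Hence $m_I(P^n\ph)$ converges to a limit $\mu_f(\ph)$ independent of $I$. The stated estimate follows from \eqref{eq-short} and $\theta\geqslant\frac12$. The functional $\mu_f$ is positive, normalized and $P$-invariant, so it is a balanced measure. Finally, let $\ph\geqslant0$ be non-zero. Since stable leaves are dense, $m_I(\ph)$ has a positive lower bound over all sufficiently long arcs. Therefore $\mu_f(\ph)>0$.
\end{proof}

\begin{rmk}\label{rmk-iterate}
The measure $\mu_f$ is also balanced for the map we had before passing to an iterate. Indeed, the operator of that map also sends each $m_I$ to a mean of measures $m_{I'}$, and the limit does not depend on the arc.
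\end{rmk}

Fix an even real Schwartz function $\vartheta$ whose Fourier transform equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Define the average at scale $h$ along the stable leaf by
\[
\Theta_h\psi(x)=\int_\RR\psi(\sigma_x(ht))\,\vartheta(t)\,dt.
\]

\begin{cor}\label{cor-low}
For all $x\in\TT^2$, $n\geqslant0$ and $0<h\leqslant1$,
\[
|\Theta_hP^n\ph(x)-\mu_f(\ph)|\leqslant Ch^{-1}\theta^n\|\ph\|_{\Lip}.
\]
\end{cor}

\begin{proof}
Let $I(s)=\sigma_x([-hs,hs])$. Then $\Theta_h\psi(x)=\int_0^\infty-2s\,\vartheta'(s)\,m_{I(s)}(\psi)\,ds$ and $|I(s)|\geqslant C^{-1}\min\{1,hs\}$. Apply Proposition \ref{prop-arcs} under the integral.
\end{proof}

\section{Decay of oscillations along stable leaves}\label{sec-osc}

In this section $f$ has no flat point. By compactness, there is a smallest $q\geqslant1$ with $S_q=\emptyset$. Put $S=S_{q-1}$, a non-empty compact set with $f^{-1}(S)\subset S$. Our main estimate is the following.

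\begin{prop}\label{prop-high}
There is $\gamma>0$ such that for all $x\in S$, $n\geqslant0$ and $0<h\leqslant1$,
\[
|\Theta_{h/2}P^n\ph(x)-\Theta_hP^n\ph(x)|\leqslant Ch^\gamma\|\ph\|_{\Lip}.
\]
\end{prop}

We prepare the proof in the next four subsections.

\subsection{The leading coefficient}

For $y\in S$ and $\omega\in\Omega_y$, let $c_y(\omega)$ be $\gamma^{(q)}_{y,\omega}(0)/q!$ minus its mean over $\Omega_y$. Then $c_y$ is uniformly bounded, $\EE_yc_y=0$, and
\begin{equation}\label{eq-taylor}
\gamma_{y,\omega}(u)-\gamma_{y,\omega'}(u)=\big(c_y(\omega)-c_y(\omega')\big)u^q+O(|u|^{q+1}).
\end{equation}

\begin{lem}\label{lem-c}
\begin{enumerate}
\item If $\omega,\omega'$ lie in one cylinder of length $j$, then $|c_y(\omega)-c_y(\omega')|\leqslant C4^{-j}$.
\item $\EE_yc_y^2\geqslant C^{-1}$ for all $y\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
In the charts at $z$ and $fz$, the derivative of $f$ at the origin is triangular with diagonal entries $\kappa(z)$ and $\lambda(z)$. So two graphs through the origin differing by $au^q+O(|u|^{q+1})$ are sent to graphs differing by $\lambda(z)\kappa(z)^{-q}au^q+O(|u|^{q+1})$. Since $\lambda\kappa^{-q}\leqslant\frac14$ and all points of a past of $y$ lie in $S$, the first item follows.

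The function $c_y$ is continuous, and it is not constant because $S_q=\emptyset$. Hence $\EE_yc_y^2$ is a positive continuous function of $y$ on the compact set $S$.
\end{proof}

\subsection{A martingale on the tree of preimages}

Let $\mathcal B$ be the space of bounded continuous real functions on $\RR$ whose Fourier transform is supported in $\{1\leqslant|\xi|\leqslant4\}$. We use the inner product norm
\[
\|g\|^2=\int_\RR\frac{g(t)^2}{1+t^2}\,dt
\]
and the translations $T_sg(t)=g(t-s)$. Since $\|T_sg\|\leqslant C(1+|s|)\|g\|$, convolution with a Schwartz function is bounded for this norm. On $\mathcal B$, the identity, the derivative and its inverse are all convolutions with Schwartz functions. Hence, for $g\in\mathcal B$ and $|s|,|s'|\leqslant1$,
\begin{equation}\label{eq-B}
\begin{gathered}
|g(0)|\leqslant C\|g\|,\qquad C^{-1}\|g\|\leqslant\|\partial g\|\leqslant C\|g\|,\\
\|T_sg-T_{s'}g\|\leqslant C|s-s'|\,\|g\|,\qquad\|T_sg-g+s\,\partial g\|\leqslant Cs^2\|g\|.
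\end{gathered}
\end{equation}
Let $\chi(t)=2\vartheta(2t)-\vartheta(t)$. Convolution with $\chi$ sends bounded functions to $\mathcal B$.

Now fix $x\in S$, $n\geqslant0$, $h\in(0,1]$ and a real $\ph$ with $\|\ph\|_{\Lip}\leqslant1$. A \emph{vertex of depth $\ell$} is a point $y\in f^{-\ell}(x)$, the depth being part of the data. Its children are its $D$ preimages. All vertices lie in $S$. The \emph{scale} of $y$ is
\[
h(y)=h\prod_{i=0}^{\ell-1}\lambda(f^iy)^{-1}.
\]
For $y$ of depth $\ell\leqslant n$ and $\omega=(y_j)\in\Omega_y$, define
\[
\psi_{y,\omega}(t)=\ph\big(f_\omega^{-(n-\ell)}\sigma_y(h(y)t)\big),\qquad g_{y,\omega}=\chi*\psi_{y,\omega},\qquad g_y=\EE_y\,g_{y,\omega}.
\]
By \eqref{eq-sigma}, $\psi_{y,\omega}(t)=\ph(\sigma_z(h(z)t))$, where $z=y_{n-\ell}$ is the vertex of depth $n$ on $\omega$. So $g_{y,\omega}=g_z$. For a vertex $y$ of depth greater than $n$, put $g_y=g_z$, where $z$ is its ancestor of depth $n$.

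With these definitions, $(g_{y_j})_{j\geqslant0}$ is a bounded, eventually constant martingale on $\Omega_y$ with values in $\mathcal B$. At the root,
\begin{equation}\label{eq-root}
g_x(0)=\Theta_{h/2}P^n\ph(x)-\Theta_hP^n\ph(x).
\end{equation}
Write $\Delta_j=g_{y_j}-g_{y_{j-1}}$ and
\[
R(y)=\sum_{j\geqslant1}2^{-j}\,\EE_y\|\Delta_j\|^2,\qquad N(y)=\sum_{j\geqslant0}2^{-j-1}\,\EE_y\|g_{y_j}\|^2.
\]
Let $N^+(y)$ be the mean of $N$ over the children of $y$. Orthogonality of martingale differences gives
\begin{equation}\label{eq-N}
N(y)=\|g_y\|^2+R(y),\qquad N^+(y)=\|g_y\|^2+2R(y).
\end{equation}

Let $\beta=\alpha/(8q)$. We use two small parameters $\tau,\eta\in(0,1)$. The first will depend only on $f$, and the second will be a power of $h$. Call a vertex $y$ of depth at most $n$ \emph{coherent} if
\[
R(y)\leqslant\tau\|g_y\|^2\quad\text{and}\quad\|g_y\|^2\geqslant\eta^\beta.
\]
By \eqref{eq-N}, we always have $N(y)\leqslant N^+(y)$. Moreover,
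\begin{equation}\label{eq-loss}
N(y)\leqslant(1-\tau/3)N^+(y)+2\eta^\beta\qquad\text{if $y$ is not coherent.}
\end{equation}
Indeed, if $R(y)>\tau\|g_y\|^2$, then $N(y)/N^+(y)\leqslant(1+\tau)/(1+2\tau)\leqslant1-\tau/3$. Otherwise $N(y)\leqslant2\|g_y\|^2<2\eta^\beta$.

At a coherent vertex, $g_{y,\omega}$ is nearly uncorrelated with regular functions of $\omega$.

\begin{lem}\label{lem-decouple}
Let $y$ be coherent. Let $\Phi(\omega)$ be bounded operators on $\mathcal B$ such that $\|\Phi(\omega)-\Phi(\omega')\|\leqslant K4^{-j}$ whenever $\omega,\omega'$ lie in one cylinder of length $j\geqslant0$. Then
\[
\big\|\EE_y[\Phi(\omega)g_{y,\omega}]-\EE_y[\Phi(\omega)g_y]\big\|\leqslant CK\sqrt\tau\,\|g_y\|.
\]
\end{lem}

\begin{proof}
We have $g_{y,\omega}-g_y=\sum_{j\geqslant1}\Delta_j$. On each cylinder of length $j-1$, the function $\Delta_j$ has mean zero and $\Phi$ varies by at most $K4^{1-j}$. Hence
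\[
\|\EE_y[\Phi\Delta_j]\|\leqslant K4^{1-j}\,\EE_y\|\Delta_j\|\leqslant K4^{1-j}2^{j/2}\sqrt{R(y)}.
\]
Now sum over $j$.
\end{proof}

\subsection{Aligned vertices}

Let $y,y'$ be vertices of the same depth $\ell\leqslant n$, with scales at most $\eta$. We call them \emph{aligned with parameter $t\in[-1,1]$} if $|h(y')/h(y)-1|\leqslant\eta^{4\beta}$ and there are $\omega_0\in\Omega_y$ and a point $w$ such that:
\begin{itemize}
\item $w=(u,\gamma_{y,\omega_0}(u))$ in the chart at $y$, with $u^q=t\,h(y)$;
\item $w=\sigma_{y'}(s)$, with $|s|\leqslant\eta^{1/2}h(y)$.
\end{itemize}

\begin{lem}\label{lem-shift}
Let $y,y'$ be aligned with parameter $t$, and put $s_\omega=t\big(c_y(\omega)-c_y(\omega_0)\big)$. If $\eta$ is small, then for every $\omega\in\Omega_y$,
\[
\|g_{y',\omega}-T_{s_\omega}g_{y,\omega}\|\leqslant C\eta^\beta.
\]
\end{lem}

\begin{proof}
Let $L=\eta^{-2\beta}$. For $|r|\leqslant L$, define
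\[
Z(r)=\frac{1}{h(y')}\,\sigma_{y'}^{-1}\circ\hol_\omega\circ\sigma_y\big(h(y)r\big).
\]
All the points of $\TT^2$ involved lie within $O(\eta^{1/(2q)})$ of $y$. By \eqref{eq-sigma} and \eqref{eq-jac}, $Z'(r)=1+O(\eta^{4\beta})$. Since $f_\omega^{-(n-\ell)}$ contracts $W^u_\omega$ and $\ph$ is Lipschitz,
\[
\psi_{y',\omega}(Z(r))=\psi_{y,\omega}(r)+O(\eta^{4\beta}).
\]

We compute $Z(0)$. Let $p$ be the signed length of the stable arc from $w$ to $\hol_\omega(y)$. This arc lies within $O(|u|)$ of $y$, so its unit tangent is $e^s(y)+O(|u|^\alpha)$. In the chart at $y$, therefore,
\[
\hol_\omega(y)=\big(u,\ \gamma_{y,\omega_0}(u)+p\big)+O(|u|^\alpha|p|).
\]
This point lies on the graph of $\gamma_{y,\omega}$. By \eqref{eq-taylor},
\[
p=\big(c_y(\omega)-c_y(\omega_0)\big)u^q+O(|u|^{q+\alpha}).
\]
As $|u|^q\leqslant h(y)\leqslant\eta$, we get $Z(0)=s_\omega+O(\eta^{4\beta})$. Hence $Z(r)=r+s_\omega+O(\eta^{2\beta})$ for $|r|\leqslant L$.

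Let $|\xi|\leqslant L/2$. Using the decay of $\chi$ and changing variables, we obtain
\begin{align*}
g_{y',\omega}(\xi)&=\int_{-L}^L\chi(\xi-Z(r))\,\psi_{y',\omega}(Z(r))\,Z'(r)\,dr+O(L^{-1})\\
&=\int_\RR\chi(\xi-s_\omega-r)\,\psi_{y,\omega}(r)\,dr+O(\eta^{2\beta})=T_{s_\omega}g_{y,\omega}(\xi)+O(\eta^{2\beta}).
\end{align*}
Both functions are uniformly bounded, so the region $|\xi|>L/2$ contributes $O(L^{-1/2})=O(\eta^\beta)$ to the norm.
\end{proof}

The next lemma is the source of cancellation.

\begin{lem}\label{lem-gap}
There is $\e_0\in(0,1)$ such that for every $\e\in(0,\e_0)$ there are $\tau,\eta_0>0$, depending only on $f$ and $\e$, with the following property. If $\eta\leqslant\eta_0$ and $y,y'$ are aligned with $\e\leqslant|t|\leqslant\e_0$, then $y$ and $y'$ are not both coherent.
\end{lem}

\begin{proof}
Take $\e_0$ so small that $|s_\omega|\leqslant1$. Suppose that both vertices are coherent, and write $c=c_y$, $\EE=\EE_y$ and $G=\|g_y\|$. Since $G\geqslant\eta^{\beta/2}$, the error in Lemma \ref{lem-shift} is at most $\sqrt\tau\,G$ once $\eta$ is small in terms of $\tau$.

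By Lemma \ref{lem-c} and \eqref{eq-B}, Lemma \ref{lem-decouple} applies with $K=O(1)$ to each of the families $T_{s_\omega}$, $c(\omega)T_{s_\omega}$ and $c(\omega)\mathrm{Id}$. Below, $O(\cdot)$ refers to the norm of $\mathcal B$.

Averaging Lemma \ref{lem-shift} over $\omega$ gives $g_{y'}=\EE[T_{s_\omega}g_y]+O(\sqrt\tau\,G)$. Hence $\|g_{y'}\|\leqslant CG$. Since $y'$ is coherent and $\EE c=0$, it follows that
\[
\EE[c(\omega)g_{y',\omega}]=O(\sqrt\tau\,G).
\]
On the other hand, Lemma \ref{lem-shift}, the coherence of $y$ and \eqref{eq-B} give
\begin{align*}
\EE[c(\omega)g_{y',\omega}]&=\EE[c(\omega)T_{s_\omega}g_y]+O(\sqrt\tau\,G)\\
&=-t\,\EE[c^2]\,\partial g_y+O\big((t^2+\sqrt\tau)G\big).
\end{align*}
We have $\EE[c^2]\geqslant C^{-1}$ and $\|\partial g_y\|\geqslant C^{-1}G$. Comparing the two expressions, we find $|t|\leqslant C(t^2+\sqrt\tau)$. This is impossible if $C\e_0<\frac12$ and $C\sqrt\tau<\e/2$.
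\end{proof}

\subsection{Counting branches}

Assume $h\leqslant\eta$. A vertex $y$ of depth $1\leqslant\ell\leqslant n$ is an \emph{exit vertex} if $h(fy)\leqslant\eta<h(y)$. In this case $h(y)\leqslant\Lambda\eta$. We put
\[
J(y)=\{k\in\{1,\dots,\ell\}\mid f^ky\text{ is not coherent}\}.
\]

\begin{lem}\label{lem-count}
There are $\tau,\eta_0>0$ and $M\geqslant1$, depending only on $f$, such that the following holds for $\eta\leqslant\eta_0$. For every $\ell$ and every $J\subset\{1,\dots,\ell\}$, there are at most $C\eta^{-5}M^{\#J}$ exit vertices $y$ of depth $\ell$ with $J(y)=J$.
\end{lem}

\begin{proof}
Divide these vertices into $O(\eta^{-5})$ classes such that, within one class,
\[
d(y,y')\leqslant\eta^2\quad\text{and}\quad|h(y')/h(y)-1|\leqslant\eta.
\]
It suffices to show that each class $Y$ has at most $M^{\#J}$ elements.

Let $\e_1=\e_0/(2\Lambda^2)$. For $y,y'\in Y$ and $0\leqslant i\leqslant\ell$, put
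\[
d_i(y,y')=\frac{d(f^iy,f^iy')}{h(f^iy)^{1/q}}.
\]
Then $d_0\leqslant\eta<\e_1$, and $d_{i+1}\leqslant\Lambda^2d_i$ by \eqref{eq-norm}.

If $d_i<\e_1$ for all $i<k$, then $d(f^iy,f^iy')\leqslant(2^{-i}\Lambda\eta)^{1/q}$ for these $i$. Since $\log\lambda$ is $\alpha$-H\"older, it follows that
\begin{equation}\label{eq-ratio}
h(f^iy')/h(f^iy)=1+O(\eta^{\alpha/q})\qquad\text{for all }i\leqslant k.
\end{equation}
If $y\neq y'$, there is a first $k\in\{1,\dots,\ell\}$ with $d_k(y,y')\geqslant\e_1$. Otherwise the two orbits would stay very close until they meet at $x$, contradicting the local injectivity of $f$. We call $k$ the \emph{separation time} of $(y,y')$.

\begin{claim}\label{claim-sep}
For suitable $\tau$ and $\eta_0$, every separation time belongs to $J$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-sep}]
Take any past of $y$, and let $w$ be the point where the corresponding local unstable curve meets $W^s_{loc}(y')$. Then $w=\sigma_{y'}(s)$ with $|s|\leqslant C\eta^2\leqslant C\eta h(y')$. By \eqref{eq-sigma},
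\[
f^iw=\sigma_{f^iy'}(s_i)\quad\text{with}\quad|s_i|\leqslant C\eta\,h(f^iy').
\]
Let $k$ be the separation time. By \eqref{eq-ratio},
\[
\frac{d(f^iy,f^iw)}{h(f^iy)^{1/q}}=d_i(y,y')+O(\eta)\qquad\text{for }i\leqslant k.
\]
In particular $f^iw$ stays close to $f^iy$ for $i\leqslant k$. By induction, $f^kw$ lies on a local unstable curve of $f^ky$.

Let $u$ be the first coordinate of $f^kw$ in the chart at $f^ky$. The slopes of unstable curves are bounded and $\e_1\leqslant d_k\leqslant\Lambda^2\e_1$. So, for small $\eta$,
\[
C^{-1}\e_1\leqslant|u|\,h(f^ky)^{-1/q}\leqslant\e_0.
\]
Together with \eqref{eq-ratio}, this shows that $f^ky$ and $f^ky'$ are aligned with $\e\leqslant|t|\leqslant\e_0$, where $\e=(\e_1/C)^q$ depends only on $f$. Take the $\tau$ given by Lemma \ref{lem-gap} for this $\e$. Then one of the two vertices is not coherent, so $k\in J(y)\cup J(y')=J$.
\end{proof}

Write $J=\{k_1<\dots<k_m\}$ and $k_0=0$. We construct sets $Y=Y_0\supset\dots\supset Y_m$ such that $\#Y_j\geqslant\#Y_{j-1}/M$ and all pairs in $Y_j$ satisfy $d_i<\e_1$ for $i\leqslant k_j$.

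Suppose that $Y_{j-1}$ is given. By the claim, its pairs satisfy $d_i<\e_1$ for all $i<k_j$, and hence $d_{k_j}\leqslant\Lambda^2\e_1$. Let $h_*$ be the smallest scale of a vertex in $f^{k_j}(Y_{j-1})$. By \eqref{eq-ratio}, all these scales are at most $2h_*$. So $f^{k_j}(Y_{j-1})$ has diameter at most $2\Lambda^2\e_1h_*^{1/q}$. It can be divided into $M=M(\Lambda)$ sets of diameter less than $\e_1h_*^{1/q}$. Let $Y_j$ be the largest of the corresponding parts of $Y_{j-1}$.

No pair in $Y_m$ has its separation time in $J$. By the claim, $Y_m$ is a single vertex. Thus $\#Y\leqslant M^m$.
\end{proof}

\subsection{Proof of the main estimate}

\begin{proof}[Proof of Proposition \ref{prop-high}]
Let $\tau$, $\eta_0$ and $M$ be given by Lemma \ref{lem-count}. Put
\[
\eta=h^\delta,\qquad\delta=\min\Big\{\frac12,\ \frac{\log D}{24\log\Lambda}\Big\},\qquad\ell_0=\frac{\log(1/h)}{2\log\Lambda}.
\]
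We may assume $\eta\leqslant\eta_0$, since the estimate is trivial when $h$ is bounded away from zero.

Follow a random past of $x$, and stop at the first vertex $y$ which has scale greater than $\eta$ or depth $n$. This takes at most $1+\log_2(1/h)$ steps. Let $k(y)$ be the number of non-coherent vertices met strictly before $y$. Iterating $N\leqslant N^+$ and \eqref{eq-loss}, we get
\begin{equation}\label{eq-stop}
N(x)\leqslant\EE_x\big[(1-\tau/3)^{k(y)}N(y)\big]+2\eta^\beta\big(1+\log_2(1/h)\big).
\end{equation}
There are two possibilities for $y$.

First, $y$ may have depth $n$ and scale at most $\eta$. Then $R(y)=0$, and
\[
|\ph(\sigma_y(h(y)t))-\ph(y)|\leqslant C\min\{1,\eta|t|\}\leqslant C(\eta|t|)^{1/4}.
\]
Since $\int\chi=0$, we obtain $|g_y(t)|\leqslant C\eta^{1/4}(1+|t|)^{1/4}$. So $N(y)=\|g_y\|^2\leqslant C\eta^{1/2}$.

Otherwise $y$ is an exit vertex. Then $k(y)=\#J(y)$ and $N(y)\leqslant C$. Its depth $\ell$ satisfies $\Lambda^\ell h>\eta$, so $\ell\geqslant\ell_0$. Choose $\zeta>0$, depending only on $M$ and $D$, such that
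\[
\sum_{i\leqslant\zeta\ell}\binom{\ell}{i}M^i\leqslant D^{\ell/2}\qquad\text{for all }\ell\geqslant1.
\]
Each vertex of depth $\ell$ has probability $D^{-\ell}$. By Lemma \ref{lem-count}, the probability of stopping at an exit vertex with $\#J(y)\leqslant\zeta\ell$ is at most
\[
C\eta^{-5}\sum_{\ell\geqslant\ell_0}D^{-\ell/2}\leqslant C\eta^{-5}h^{6\delta}=C\eta.
\]
All other exit vertices have $k(y)\geqslant\zeta\ell_0$.

Substituting these bounds into \eqref{eq-stop} yields
\[
N(x)\leqslant C\Big(\eta^{1/2}+(1-\tau/3)^{\zeta\ell_0}+\eta^\beta\big(1+\log(1/h)\big)\Big)\leqslant Ch^{2\gamma}
\]
for some $\gamma>0$ depending only on $f$. Since $|g_x(0)|^2\leqslant C\|g_x\|^2\leqslant CN(x)$, the proposition follows from \eqref{eq-root}.
\end{proof}

\section{Equidistribution at every point}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thm-B}]
$(5)\Rightarrow(1)$. Pass to an iterate as in Subsection \ref{subsec-affine}, and let $S$ be as in Section \ref{sec-osc}. Let $x\in S$ and $\|\ph\|_{\Lip}\leqslant1$. Since $P^n\ph$ is continuous, $\Theta_hP^n\ph(x)\to P^n\ph(x)$ as $h\to0$. Sum Proposition \ref{prop-high} over the scales $2^{-j}h$ and apply Corollary \ref{cor-low}. This gives
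\[
|P^n\ph(x)-\mu_f(\ph)|\leqslant C(h^\gamma+h^{-1}\theta^n).
\]
Taking $h=\theta^{n/2}$, we obtain \eqref{eq-main} for all $x\in S$, with a new rate.

The set $S$ is non-empty and closed, and it contains all preimages of its points. So it contains the support of $\mu_f$, which is $\TT^2$. Thus \eqref{eq-main} holds at every point.

$(1)\Rightarrow(2)$. If $\nu$ is balanced, then $\nu(\ph)=\nu(P^n\ph)\to\mu(\ph)$. In particular $\mu=\mu_f$.

$(2)\Rightarrow(3)$. Let $K$ be the closure of $\bigcup_nf^{-n}(x)$. Since $f$ is open, $f^{-1}(K)\subset K$. Any limit of Ces\`aro averages of the distributions of preimages of $x$ is a balanced measure supported in $K$. By uniqueness and Remark \ref{rmk-iterate}, it equals $\mu_f$. Hence $K=\TT^2$.

$(3)\Rightarrow(4)$. The set $S_1$ is closed, and $S_1\neq\TT^2$ because $f$ is not special. By \eqref{eq-back} and (3), it is empty.

$(4)\Rightarrow(5)$ is immediate.
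\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
If $f$ is special, apply Proposition \ref{prop-special}. Otherwise $f$ has no flat point by Lemma \ref{lem-analytic}. Then Theorem \ref{thm-B} applies, and the limit $\mu_f$ has full support.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-D}]
For the first item, take a non-zero Lipschitz function $\ph\geqslant0$ supported in the given open set $U$. By Theorem \ref{thm-A}, $P^n\ph>0$ everywhere for large $n$. Hence $f^n(U)=\TT^2$.

For the second item, every point has two unstable directions by Theorems \ref{thm-A} and \ref{thm-B}. Given a past $\omega=(x_j)$ of $x$, push two distinct unstable directions at $x_j$ forward by $Df^j$. We get two distinct unstable directions at $x$, and both tend to $E^u_\omega(x)$ as $j\to\infty$. So the unstable directions at $x$ form a compact set without isolated points, which is uncountable.

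For the third item, unstable directions depend continuously on the point, the past and the map in the $C^1$-topology. So condition (4) of Theorem \ref{thm-B} is $C^1$-open, and so is being non-special. Condition (4) holds for all non-special analytic maps, and analytic maps are $C^\infty$-dense. It remains to recall why non-special maps are $C^\infty$-dense, cf.\ \cite{MP,Prz}.

Let $f$ be special, let $p$ be a fixed point, and let $p'\neq p$ be a preimage of $p$. Take a small ball around $p'$. Since $D\geqslant2$, some past of $p'$ never returns to this ball. Precompose $f$ with a diffeomorphism close to the identity, supported in the ball and fixing $p'$, whose derivative at $p'$ is a small non-trivial rotation. This changes the unstable direction at $p$ for the chosen past through $p'$, but not for the constant past.
\end{proof}

\section{Smooth examples with a totally invariant Cantor set}\label{sec-example}

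We first build the map on a large finite cover of $\TT^2$, where a small perturbation suffices. We then identify the cover with $\TT^2$.

\begin{proof}[Proof of Theorem \ref{thm-C}]
Use linear coordinates $v=(v^u,v^s)$ on $\RR^2$ which diagonalize $A$, and the maximum norm. Choose $\rho>0$ such that non-zero vectors of $\ZZ^2$ have norm greater than $8\rho$. Write
\[
B=A^N=\mathrm{diag}(a,b),\qquad D=|ab|.
\]
Take $N$ so large that $|a|\geqslant2$, $|b|\leqslant\frac12$, and the $\ZZ^2$-translates of $[-\rho,\rho]\times[-\rho/|b|,\rho/|b|]$ cover $\RR^2$. This is possible because the stable line is dense in $\TT^2$. Applying $B$, we find a set $\mathcal D\subset\ZZ^2$ of representatives of $\ZZ^2/B\ZZ^2$ with
\[
|d^u|\leqslant|a|\rho\quad\text{and}\quad|d^s|\leqslant\rho\qquad\text{for all }d\in\mathcal D.
\]

Let $m$ be large and $X_m=\RR^2/B^m\ZZ^2$. The matrix $B$ acts on $X_m$ as a covering with $D$ sheets. For a word $w=(w_0,\dots,w_{m-1})\in\mathcal D^m$, put
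\[
n_w=\sum_{i=0}^{m-1}B^iw_i,\qquad I_w=\{(n_w^u+u,\,0)\mid|u|\leqslant2\rho\}\subset X_m.
\]
The vectors $n_w$ represent the distinct classes of $\ZZ^2/B^m\ZZ^2$. So the squares $Q_w=n_w+[-4\rho,4\rho]^2$ are embedded and pairwise disjoint in $X_m$. Since $|n_w^s|\leqslant2\rho$, we have $I_w\subset n_w+[-2\rho,2\rho]^2$.

Fix a smooth Hamiltonian vector field supported in $(-4\rho,4\rho)^2$ and equal to $(0,1)$ on $[-3\rho,3\rho]^2$. On $Q_w$, let $\Phi$ be the map at time $b^{m-1}w_{m-1}^s$ of the flow of this field, translated to $n_w$. Let $\Phi$ be the identity elsewhere. Then $\Phi$ preserves area, translates $I_w$ by $(0,b^{m-1}w^s_{m-1})$, and satisfies
\begin{equation}\label{eq-Phi}
\|\Phi-\mathrm{Id}\|_{C^k}\leqslant C_k|b|^m,
\end{equation}
with $C_k$ independent of $m$. Define $g=B\circ\Phi:X_m\to X_m$.

\begin{claim}\label{claim-cantor}
There is a Cantor set $K\subset X_m$ with $g^{-1}(K)=K$.
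\end{claim}

\begin{proof}[Proof of Claim \ref{claim-cantor}]
Let $z=(n_w^u+u,0)\in I_w$. For $d\in\mathcal D$, put $w'=(w_1,\dots,w_{m-1},d)$ and
\[
z_d=\Big(n_{w'}^u+\frac{u+w_0^u}{a},\ 0\Big).
\]
Since $|u+w_0^u|\leqslant2\rho+|a|\rho\leqslant2|a|\rho$, we have $z_d\in I_{w'}$. Using $an_{w'}^u+w_0^u=n_w^u+a^md^u$, we compute
\[
g(z_d)=\big(n_w^u+u+a^md^u,\ b^md^s\big)=z+B^md,
\]
which equals $z$ in $X_m$. The $D$ points $z_d$ lie in different squares, so they are all the preimages of $z$.

Thus $W=\bigcup_wI_w$ satisfies $g^{-1}(W)\subset W$. As $g$ is a covering, $g^{-j}(W)$ consists of $D^{m+j}$ disjoint segments, each of length $4\rho|a|^{-j}$. Each $I_{w'}$ contains $D$ segments of $g^{-1}(W)$, one for each choice of $w_0$. Pulling back, each segment of $g^{-j}(W)$ contains $D$ segments of $g^{-j-1}(W)$. Hence $K=\bigcap_jg^{-j}(W)$ is a Cantor set with $g^{-1}(K)=K$.
\end{proof}

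The ring $\ZZ[A]$ is an order in a real quadratic field. By Dirichlet's unit theorem, it contains a hyperbolic matrix $U\in GL_2(\ZZ)$, which is diagonal in our coordinates. Choose $j=j(m)\in\ZZ$ such that both eigenvalues of $L_m=U^jB^{-m}$ have modulus within a factor independent of $m$ of $D^{-m/2}$.

The map $L_m$ commutes with $B$ and sends $B^m\ZZ^2$ onto $\ZZ^2$. So it identifies $X_m$ with $\TT^2$. Put
\[
f_m=L_m\circ g\circ L_m^{-1},\qquad K_m=L_m(K).
\]
Then $f_m^{-1}(K_m)=K_m$. The covering $f_m$ has $D$ sheets and constant Jacobian of modulus $D$, so it preserves area. By \eqref{eq-Phi},
\[
\|f_m-B\|_{C^k}\leqslant C_k'\,|b|^mD^{m(k-1)/2}=C_k'\big(|\lambda_s|^2|\det A|^{k-1}\big)^{Nm/2}.
\]
This gives the required convergence. Since $k=1$ is allowed, $f_m$ is Anosov for all large $m$.
\end{proof}

\end{document}
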